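\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmKKM}{Theorem KKM}
\newtheorem*{thmH}{Theorem HLLS}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\oo}{\mathscr O}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

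\begin{document}
\title{Flux groups of non-uniruled projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the symplectic flux group of a non-uniruled projective manifold is, up to finite index, the period lattice of its connected automorphism group. The main step is to attach to each loop of symplectomorphisms a linear form which is nonnegative on the pseudo-effective cone.
\end{abstract}

\section{Introduction}
The flux of a loop of symplectomorphisms of a closed symplectic manifold $(X,\omega)$, generated by vector fields $V_t$, is the class $\int_0^1[\iota_{V_t}\omega]\,dt\in H^1(X,\R)$. These classes form the \emph{flux group} $\Gamma_\omega$, and the quotient of $\Symp_0(X,\omega)$ by the Hamiltonian group is $H^1(X,\R)/\Gamma_\omega$. Ono \cite{on} proved that $\Gamma_\omega$ is discrete, but there is no general method for computing it.

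The evident source of flux is a circle action. K\k{e}dra, Kotschick and Morita \cite[\S 1.2]{kkm} raised the possibility that there is no other. They did so for the flux of a volume form, and on a K\"ahler manifold $\Gamma_\omega$ embeds in the volume flux group by the hard Lefschetz theorem. They confirmed this in real dimension three:

\begin{thmKKM}\cite[Theorem 2]{kkm}
Let $M$ be a closed oriented $3$-manifold whose volume flux group is nonzero. Then

(1) $M$ is Seifert fibred.

(2) Each loop with nonzero volume flux has a multiple which is realized by a circle action without fixed points.
\end{thmKKM}

For projective varieties it is already difficult to decide which circle actions exist. Han, Li, Liu and Shen recently obtained the following bound:

\begin{thmH}\cite[Theorem C]{hlls}
Let $X$ be a smooth projective $n$-fold of maximal Albanese dimension. Then a compact connected Lie group which acts smoothly and effectively on $X$ is a torus of dimension at most $2(n-\kappa(X))$.
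\end{thmH}

The hypothesis on the Albanese map cannot be removed, since the same authors construct a smooth circle action on a threefold with ample canonical bundle. Both theorems draw on the size of the fundamental group. Other criteria show that $\Gamma_\omega=0$ when $c_1$ is a nonzero multiple of $[\omega]$ \cite{m1,lo}, or when $X$ is K\"ahler and has a nonzero characteristic number \cite{kkm}; see also \cite{lmp,at}. They do not determine $\Gamma_\omega$ when it is nonzero. To our knowledge, they also leave open whether it vanishes for every variety of general type.

We determine the flux group, up to finite index, for all projective manifolds which are not uniruled.

\begin{thm}\label{result}
Let $X$ be a smooth complex projective variety which is not uniruled, and let $\omega$ be any K\"ahler form on $X$. Then

(1) $\Gamma_\omega$ has rank $2h^0(X,T_X)$. In particular, $\Gamma_\omega=0$ if $X$ is of general type.

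(2) A positive multiple of each element of $\Gamma_\omega$ is the flux of a symplectic circle action which is conjugate to a holomorphic one.

(3) A compact connected Lie group which acts effectively on $(X,\omega)$ by symplectomorphisms is a torus of dimension at most $2h^0(X,T_X)$. This bound is attained.
\end{thm}

Thus the question of K\k{e}dra, Kotschick and Morita has a positive answer for the symplectic flux of these varieties. We do not treat volume-preserving loops or general symplectic manifolds. Statement (2) concerns the flux of a loop, and cannot be improved to one about its homotopy class \cite{ke}.

The proof has two parts. We first twist the Cauchy-Riemann equation by a high iterate of the loop, and obtain large holomorphic discs through a very general point with an asymptotically sharp bound on their area. Extracting curves from fibrations over the sphere is a technique of Gromov \cite{gr} and Seidel \cite{se}. The new point is that the bound stays uniform while the K\"ahler form degenerates to a K\"ahler current. This gives an inequality for pseudo-effective classes. In the second part we deduce from it that certain direct images on an abelian variety are numerically flat, which produces vector fields on $X$. This way of trivializing a fibration is borrowed from Cao and H\"oring \cite{ch,ca}. The minimal model program is not used.

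Section 2 collects the facts we need on loops, currents and holomorphic curves. Section 3 proves the inequality, for all non-uniruled compact K\"ahler manifolds. Section 4 proves Theorem \ref{main}, a more precise form of Theorem \ref{result}. Examples are given in Section 5.

\section{Preliminaries}
\subsection{Notations}
Throughout, $(X,J,\omega)$ is a connected compact K\"ahler manifold of dimension $n$.

We regard $H_1(X,\R)$ as the complex vector space dual to $H^0(X,\Omega^1_X)$.

The union of the rational curves in $X$ is a countable union of closed analytic subsets. So if $X$ is not uniruled, a very general point lies on no rational curve.

A \emph{loop} is a smooth family $\gamma=(\gamma_t)_{t\in\R/\Z}$ of diffeomorphisms of $X$ with $\gamma_0=\mathrm{id}$. We write $V_t$ for its generating vector field, and $v_\gamma\in H_1(X,\Z)/\mathrm{torsion}$ for the class of an orbit. It is an \emph{$\omega$-loop} if every $\gamma_t$ preserves $\omega$.

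\subsection{The derivation of a loop}
The material here is standard, cf.\ \cite{bl,lo,lmp}. View a loop as a map $\gamma\colon\R/\Z\times X\to X$, and write
$$
\gamma^*x=1\otimes x+[dt]\otimes\partial_\gamma x,\qquad x\in H^*(X,\Q).
$$
Then $\partial_\gamma$ is a graded derivation of degree $-1$. It depends only on the homotopy class of $\gamma$, and on $H^1$ it is evaluation at $v_\gamma$. For an $\omega$-loop we have $\Flux(\gamma)=\partial_\gamma[\omega]$. Moreover $\partial_\gamma c_k(X)=0$ for all $k$, since the maps $d\gamma_t$ identify the symplectic vector bundles $\mathrm{pr}_X^*TX$ and $\gamma^*TX$.

Let $\partial$ be any derivation of degree $-1$ of $H^*(X,\R)$, and let $v\in H_1(X,\R)$ be its restriction to $H^1$. Applying $\partial$ to the relation $a\xi^n=0$, we get
\begin{equation}\label{lef}
a(v)\int_X\xi^n=n\int_X a\cdot\partial\xi\cdot\xi^{n-1},\qquad a\in H^1(X,\C),\ \xi\in H^2(X,\R).
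\end{equation}
The hard Lefschetz theorem holds for all $\xi$ near $[\omega]$. Hence $v$ determines $\partial$ on $H^2$, and $\partial[\omega]$ is the image of $v$ under a fixed linear isomorphism $H_1(X,\R)\to H^1(X,\R)$. In particular, $\Gamma_\omega$ is isomorphic to the group of orbit classes of $\omega$-loops.

Given a loop $\gamma$ and a class $\xi\in H^2(X,\R)$, let $\alpha_\xi$ be the holomorphic one-form with $[\im\alpha_\xi]=\partial_\gamma\xi$. We define a linear form on $H^2(X,\R)$ by
$$
h_\gamma(\xi):=\re\alpha_\xi(v_\gamma).
$$
Endow $H^0(X,\Omega_X^1)$ with the Hermitian product
$$
\langle\beta,\beta'\rangle=n\int_X\tfrac i2\,\beta\wedge\overline{\beta'}\wedge\omega^{n-1}\Big/\int_X\omega^n .
$$
Then \eqref{lef} reads
\begin{equation}\label{dual}
\beta(v_\gamma)=\langle\beta,\alpha_\omega\rangle,\qquad\beta\in H^0(X,\Omega^1_X).
\end{equation}
So $\alpha_\omega(v_\gamma)=\|\alpha_\omega\|^2=h_\gamma(\omega)$, and this number is positive if $v_\gamma\neq0$.

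\begin{lem}\label{loops}
Let $\gamma$ be an $\omega$-loop. Then

(1) $\gamma$ is homotopic to an $\omega$-loop for which $[\iota_{V_t}\omega]$ is independent of $t$.

(2) $\gamma$ is homotopic to an $\omega'$-loop for every closed two-form $\omega'$ sufficiently close to $\omega$.
\end{lem}
\begin{proof}
(1) Let $\beta_t$ be the harmonic form in the class $t\Flux(\gamma)-\int_0^t[\iota_{V_s}\omega]\,ds$. It is periodic in $t$. Let $\theta_t$ be the time-one map of the symplectic vector field dual to $\beta_t$. Scaling the $\beta_t$ shows that the loop $\theta$ is contractible, and that the path $(\theta_s)_{0\le s\le t}$ has flux $[\beta_t]$. The loop $\theta_t\gamma_t$ is as required.

(2) The forms $(1-s)\omega'+s\gamma_t^*\omega'$, $0\le s\le1$, are cohomologous and close to $\omega$, hence symplectic. Apply Moser's method in $s$, with the primitives given by Hodge theory. We get a contractible loop $\theta$ with $\theta_t^*\gamma_t^*\omega'=\omega'$.
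\end{proof}

\subsection{Currents and holomorphic curves}
We use four known results. The first is a form of Demailly's regularization theorem.

\begin{prop}\cite[Theorem 3.2]{dp}\label{reg}
Let $\eta$ be a smooth closed real $(1,1)$-form such that $[\omega-\eta]$ is big. Then there are $\varepsilon\in(0,1]$, a closed analytic subset $Z\neq X$, and a smooth function $\psi$ on $X\setminus Z$ tending to $-\infty$ along $Z$, such that

(1) $\omega+\ddb\psi\ge\eta+\varepsilon\omega$ on $X\setminus Z$.

(2) On some smooth modification $\mu\colon X'\to X$, the function $\psi\circ\mu$ has the form $\sum a_j\log|x_j|^2+(\mbox{smooth})$ in suitable local coordinates, with constants $a_j\ge0$.
\end{prop}

\begin{prop}\cite{po}\label{morse}
Let $\xi,\eta$ be nef real $(1,1)$-classes on an $n$-dimensional compact K\"ahler manifold. If $\xi^n>n\,\xi^{n-1}\eta$, then $\xi-\eta$ is big.
\end{prop}

Call an almost complex structure on $\PP^1\times X$ \emph{fibred} if the projection to $\PP^1$ is holomorphic and the induced structures on the fibres are $\omega$-compatible.

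\begin{prop}\label{section}
Let $\tilde J$ be a fibred structure which equals $J$ on $\{0\}\times X$, and let $x\in X$ lie on no rational curve. Then there is a smooth map $y\colon\PP^1\to X$ with $\tilde J$-holomorphic graph such that $y(0)=x$ and $\int y^*\omega\le0$.
\end{prop}
\begin{proof}
Both $\tilde J$ and the product structure are tamed by $\kappa\,\omega_{\PP^1}+\omega$ for $\kappa\gg0$. For the product structure, the stable spheres in the class $[\PP^1\times\mathrm{pt}]$ are the constant sections, which are unobstructed. So the Gromov-Witten invariant of this class with one point constraint is $1$. It is independent of the tame structure \cite{lt,sie}; see also \cite{fo,m2}. Hence a stable $\tilde J$-sphere in this class passes through $(0,x)$. One of its components is the graph of a map $y$. The others lie in fibres and have nonnegative $\omega$-area, so $\int y^*\omega\le0$. No nonconstant vertical component contains $(0,x)$, so $y(0)=x$.
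\end{proof}

The last result is Gromov compactness, including the fact that bubbles connect.

\begin{prop}\cite[Chapters 4, 5]{ms}\label{compact}
Let $u_k\colon U\to X$ be holomorphic maps of bounded area from a domain $U\subset\C$. Then a subsequence converges, locally uniformly outside a finite set, to a holomorphic map $u\colon U\to X$. If $u_k(0)=x$ for all $k$, then either $u(0)=x$ or $x$ lies on a rational curve.
\end{prop}

\section{Symplectic loops and pseudo-effective classes}
Suppose that $\gamma$ comes from a holomorphic action of an elliptic curve. Then $h_\gamma$ is a positive multiple of the degree on an orbit, so it is nonnegative on pseudo-effective classes. We show that this positivity holds for all symplectic loops.

\begin{thm}\label{positive}
Let $(X,\omega)$ be a compact K\"ahler manifold which is not uniruled, and let $\gamma$ be an $\omega$-loop. Then $h_\gamma(\xi)\ge0$ for every pseudo-effective class $\xi\in H^{1,1}(X,\R)$.
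\end{thm}

\begin{rem}
This already gives $\Gamma_\omega=0$ when $X$ is of general type. Indeed, $h_\gamma(K_X)=0$ and $K_X-\varepsilon[\omega]$ is pseudo-effective for small $\varepsilon>0$, so $h_\gamma(\omega)\le0$. The theorem is false for uniruled manifolds; see Example \ref{ruled}.
\end{rem}

We may assume $v_\gamma\ne0$. Put
$$
\alpha=\alpha_\omega,\qquad\ell=\alpha(v_\gamma)>0,\qquad\eta_\omega=\frac{i}{2\ell}\,\alpha\wedge\bar\alpha .
$$
Let $\Omega$ be a K\"ahler form in the class $[\omega]$, and let $\gamma'$ be an $\Omega$-loop homotopic to $\gamma$, generated by $V'_t$. We say that $(\Omega,\gamma')$ has \emph{defect at most $\Lambda$} if
\begin{itemize}
\item[(a)] $\iota_{V'_t}\Omega=\im\alpha+dH_t$ for a smooth family of functions with $|H_t|\le\Lambda$;
\item[(b)] the function $b_t(y)=\int_0^t\alpha(V'_s)(\gamma'_sy)\,ds-t\ell$ satisfies $|b_t(y)|\le\Lambda$ on $\R\times X$.
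\end{itemize}
Note that $b_t$ is periodic in $t$. By Lemma \ref{loops} (1), we may assume that $(\omega,\gamma)$ has finite defect.

For $0<\rho<1$, let $U\subset\C$ be the interior of the ellipse $\{e^{i\vartheta}+\rho e^{-i\vartheta}\}$, with coordinate $w$. Its area is $\pi(1-\rho^2)$.

\begin{lem}\label{disc}
Assume that $(\Omega,\gamma')$ has defect at most $\Lambda$, and let $x\in X$ lie on no rational curve. Then for every $R\ge1$ there is a holomorphic map $u\colon U\to X$ with $u(0)=x$ such that

(1) $\int_Uu^*\Omega\le2\pi(1-\rho)\ell R^2+CR$.

(2) $|u^*\alpha/dw-\ell R|\le C_Q$ on each compact set $Q\subset U$.

\noindent The constant $C$ depends only on $\Lambda,\rho$, and $C_Q$ depends only on $\Lambda,\rho,Q$.
\end{lem}
\begin{proof}
Let $D=\PP^1\setminus U$. The equation $w=\tau^{-1}+\rho\tau$ defines a holomorphic function $\tau$ near $D$, which maps $D$ onto the closed unit disc and equals $e^{-i\vartheta}$ on $\partial U$. Put $\sigma(w)=2\re w/(1+\rho)$. Then
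\begin{equation}\label{bdry}
\sigma=\tau^{-1}+\tau=w+(1-\rho)\tau\qquad\mbox{on }\partial U.
\end{equation}

\emph{Step 1. Construction of $u$.} Let $J_0$ be the product structure on $\PP^1\times X$. Let $J_1$ be its pull-back to $\C\times X$ by $(w,y)\mapsto(w,\gamma'_{R\sigma(w)}y)$. Both are fibred with respect to $\Omega$. The fibred structures at a point form a vector bundle over the contractible manifold of compatible complex structures. So $J_0$ and $J_1$ are joined over $\C\times X$ by a smooth path $J_s$ of fibred structures.

For $0<\delta\le1$, let $N_\delta$ be the set of points of $D$ at distance at most $\delta$ from $U$. Choose a smooth function $s\colon\PP^1\to[0,1]$ which is $1$ on $\overline U$ and $0$ outside $U\cup N_\delta$. Apply Proposition \ref{section} to $\tilde J=J_{s(w)}$. We get $y\colon\PP^1\to X$ with $y(0)=x$ and $\int y^*\Omega\le0$. The map $y$ is holomorphic on $D\setminus N_\delta$, and
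$$
u(w):=\gamma'_{R\sigma(w)}(y(w))
$$
is smooth on $\overline U$ and holomorphic on $U$, with $u(0)=x$.

\emph{Step 2. Choice of $\delta$.} Write $w=w_1+iw_2$. Over $U\cup N_\delta$, the map $y$ satisfies an equation $\partial_2y=I\,\partial_1y+\nu$, where $I$ is $\Omega$-compatible, and $I,\nu$ range over compact sets independent of $\delta$. Hence on this set
$$
y^*\Omega\ge(C_1^{-1}|dy|^2-C_1)\,dw_1\wedge dw_2 ,
$$
where $C_1$ may depend on $\Omega,\gamma',R$ but not on $\delta$. Elsewhere $y^*\Omega\ge0$. Since $\int y^*\Omega\le0$, the $L^2$-norm of $dy$ on $N_\delta$ is bounded independently of $\delta$, and $\int_Uy^*\Omega\le C_1\area(N_\delta)$. By the Cauchy-Schwarz inequality, we can fix $\delta$ so small that
\begin{equation}\label{small}
\|y^*\alpha\|_{L^1(N_\delta)}\le1,\qquad\int_Uy^*\Omega\le1 .
\end{equation}

\emph{Step 3. The estimates.} Put $b(w)=b_{R\sigma(w)}(y(w))$ and $H(w)=H_{R\sigma(w)}(u(w))$. Both are bounded by $\Lambda$. On $\R\times X$ we have $\gamma'^*\alpha=\mathrm{pr}_X^*\alpha+d(t\ell+b_t)$. Also $du=d\gamma'_{R\sigma}\circ dy+R\,V'_{R\sigma}\,d\sigma$. Therefore, on $\overline U$,
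\begin{align}
u^*\alpha&=y^*\alpha+\ell R\,d\sigma+db,\label{alpha}\\
u^*\Omega&=y^*\Omega+R\,d\sigma\wedge(\im u^*\alpha+dH).\label{omega}
\end{align}
Let $\varphi$ be holomorphic near $D$. Then $\oint_{\partial U}\varphi\,y^*\alpha=-\int_Dd\varphi\wedge y^*\alpha$. The last integrand vanishes outside $N_\delta$, since it has type $(2,0)$ there. Moreover $\oint\varphi\,db=-\oint b\,d\varphi$. So \eqref{small} and \eqref{alpha} give
\begin{equation}\label{test}
\Big|\oint_{\partial U}\varphi\,u^*\alpha-\ell R\oint_{\partial U}\varphi\,d\sigma\Big|\le C_2\sup_{N_1}|d\varphi|,
\end{equation}
where $C_2$ depends only on $\Lambda$ and $\rho$.

Take $\varphi=(w-w_0)^{-1}$ with $w_0\in Q$. The form $\varphi\,d\tau$ is holomorphic on $D$, so $\oint\varphi\,d\sigma=2\pi i$ by \eqref{bdry}. Cauchy's formula now gives (2).

Next take $\varphi=\tau$, for which again $\oint\tau\,d\sigma=2\pi i$. Since $\oint w\,u^*\alpha=0$, we obtain from \eqref{bdry} and \eqref{test} that
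$$
\oint_{\partial U}\sigma\,u^*\alpha=2\pi i(1-\rho)\ell R+O(1),
$$
with an error bounded in terms of $\Lambda$ and $\rho$. Integrating \eqref{omega}, we find
$$
\int_Uu^*\Omega=\int_Uy^*\Omega+R\,\im\oint_{\partial U}\sigma\,u^*\alpha-R\oint_{\partial U}H\,d\sigma ,
$$
and (1) follows.
\end{proof}

The next lemma allows us to apply this with $\Omega$ arbitrarily close to a K\"ahler current.

\begin{lem}\label{moser}
Let $\eta\ge0$, let $\psi,Z,\varepsilon$ be as in Proposition \ref{reg}, and put $T=\omega+\ddb\psi$. Then for all large $k$ there are K\"ahler forms $\omega_k\in[\omega]$ and $\omega_k$-loops $\gamma^k$ homotopic to $\gamma$ such that

(1) $\omega_k\ge\varepsilon\omega$ on $X$, and $\omega_k=T$ on $\{\psi>1-k\}$.

(2) The defect of $(\omega_k,\gamma^k)$ is bounded independently of $k$.
\end{lem}
\begin{proof}
Choose a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. For real $k$ put $\omega_k=\omega+\ddb\chi(\psi+k)$, a smooth form on $X$. Evaluating $\chi'$ and $\chi''$ at $\psi+k$, we have
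$$
\omega_k=\omega'_k+\chi''\,i\partial\psi\wedge\bar\partial\psi,\qquad\omega'_k=(1-\chi')\omega+\chi'T .
$$
Thus $\varepsilon\omega\le\omega'_k\le\omega+T$ on $X\setminus Z$, and (1) holds.

We claim that there are constants $c_0,\beta>0$ such that
\begin{equation}\label{loj}
|\partial\psi|_{\omega+T}\ge c_0e^{-\beta\psi}\qquad\mbox{wherever }\psi\ll0 .
\end{equation}
Cover $X'$ by finitely many relatively compact charts as in Proposition \ref{reg} (2). At a point where $\psi\circ\mu\ll0$, some coordinate with $a_j>0$ satisfies $|x_j|\le Ce^{\beta\psi\circ\mu}$, for fixed $C,\beta>0$. There $|\partial(\psi\circ\mu)/\partial x_j|\ge a_j/|x_j|-C'$. On the other hand, $\mu^*(\omega+T)$ extends to a smooth form on $X'$, so $d\mu(\partial/\partial x_j)$ has bounded length for $\omega+T$. This proves \eqref{loj}.

Now apply Moser's method to the path $\omega_k$. With $d^c=\frac i2(\bar\partial-\partial)$ we have $\frac{d}{dk}\omega_k=d(\chi''d^c\psi)$, so the Moser vector field $Y_k$ is defined by $\iota_{Y_k}\omega_k=-\chi''d^c\psi$. Let $W$ be the $(1,0)$-vector field with $\iota_W\omega'_k=i\bar\partial\psi$. In the metric $\omega'_k$ we have $|W|^2=\partial\psi(W)=|\partial\psi|^2$, and therefore
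$$
Y_k^{1,0}=-\frac{\chi''}{2(1+\chi''|\partial\psi|^2)}\,W,\qquad|Y_k^{1,0}|\le\frac1{2|\partial\psi|} .
$$
The field $Y_k$ is supported in $\{|\psi+k|\le1\}$. Hence \eqref{loj} and the bounds on $\omega'_k$ give $|Y_k|_\omega\le Ce^{-\beta k}$ for $k\ge k_0$. This is integrable in $k$. Precede the flow of $Y_k$ by a fixed Moser isotopy from $\omega$ to $\omega_{k_0}$. We obtain diffeomorphisms $\Phi_k$ with $\Phi_k^*\omega_k=\omega$, joined to the identity by isotopies whose tracks have $\omega$-length bounded independently of $k$.

Put $\gamma^k_t=\Phi_k\gamma_t\Phi_k^{-1}$. Let $e_k(y)$ be the integral of $\alpha$ along the track from $y$ to $\Phi_k(y)$. The functions $e_k$ are uniformly bounded, and $\Phi_k^*\alpha=\alpha+de_k$. So the functions in (a) and (b) for $\gamma^k$ are given by
$$
H^k_t\circ\Phi_k=H_t-\im e_k,\qquad b^k_t\circ\Phi_k=b_t+e_k\circ\gamma_t-e_k .
$$
This proves (2).
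\end{proof}

\begin{prop}\label{threshold}
Under the assumptions of Theorem \ref{positive}, with $v_\gamma\ne0$, the class $[\omega-c\,\eta_\omega]$ is not pseudo-effective for any $c>1$.
\end{prop}
\begin{proof}
Suppose that it is. After decreasing $c$ slightly, we may assume that it is big. Apply Proposition \ref{reg} and Lemma \ref{moser} to $\eta=c\,\eta_\omega$. Choose $x\in X\setminus Z$ on no rational curve, and fix $\rho$ and $R$. Lemma \ref{disc}, applied to $(\omega_k,\gamma^k)$, gives holomorphic maps $u_k\colon U\to X$ with $u_k(0)=x$. The constants $C,C_Q$ are independent of $k$ and $R$.

As $\omega_k\ge\varepsilon\omega$, the $\omega$-areas of the $u_k$ are bounded. By Proposition \ref{compact}, a subsequence with $k\to\infty$ converges outside a finite set $\Sigma$ to a holomorphic map $u$ with $u(0)=x\notin Z$. Hence $u^{-1}(Z)$ is discrete in $U$.

Let $Q\subset U$ be compact, and let $Q'$ be a compact subset of $Q\setminus(\Sigma\cup u^{-1}(Z))$. For large $k$ in the subsequence, $u_k(Q')$ lies in $\{\psi>1-k\}$, where $\omega_k=T\ge c\,\eta_\omega$. If $\ell R\ge C_Q$, it follows that
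$$
\frac c\ell\,(\ell R-C_Q)^2\area(Q')\le\int_Uu_k^*\omega_k\le2\pi(1-\rho)\ell R^2+CR .
$$
The area of $Q'$ can be taken arbitrarily close to that of $Q$. Now let $R\to\infty$, and then let $Q$ exhaust $U$. We get $c\,\pi(1-\rho^2)\le2\pi(1-\rho)$, that is, $c\le2/(1+\rho)$. For $\rho$ close to $1$ this contradicts $c>1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{positive}.}
For small $s>0$, choose a K\"ahler form $\tilde\omega$ close to $\omega$ in the class $[\omega]+s\xi$. By Lemma \ref{loops} (2), Proposition \ref{threshold} applies to $\tilde\omega$, with the same derivation $\partial_\gamma$. Norms are still taken with respect to $\omega$. If
$$
0<c<\frac{\int\omega^n}{n\int\eta_{\tilde\omega}\wedge\omega^{n-1}}=\frac{h_\gamma(\omega)+s\,h_\gamma(\xi)}{\|\alpha_\omega+s\alpha_\xi\|^2},
$$
then $[\omega-c\,\eta_{\tilde\omega}]$ is big by Proposition \ref{morse}. Adding $s\xi$, we see that $[\tilde\omega-c\,\eta_{\tilde\omega}]$ is pseudo-effective, so $c\le1$. Thus the quotient above is at most $1$. By \eqref{dual}, this says
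$$
h_\gamma(\omega)+s\,h_\gamma(\xi)\le h_\gamma(\omega)+2s\,h_\gamma(\xi)+s^2\|\alpha_\xi\|^2 .
$$
Letting $s\to0$ gives $h_\gamma(\xi)\ge0$.\qed

\section{Proof of the main result}
In this section $X$ is projective and not uniruled. The class $[\omega]$ need not be rational. Let $O\subset H_1(X,\Q)$ be the span of the orbit classes of all $\omega$-loops. Let $V$ be the smallest Hodge substructure containing $O$, and put $2g=\dim V$. Our aim is to find $g$ independent vector fields on $X$. In the next two lemmas we assume $g>0$.

\begin{lem}\label{fibration}
There are an abelian variety $A$, a surjective morphism $f\colon X\to A$ and an $f$-ample line bundle $M$ such that

(1) $f_*\colon V\to H_1(A,\Q)$ is an isomorphism.

(2) $\partial_\gamma c_1(M)=0$ for every $\omega$-loop $\gamma$.

(3) For every $m\ge1$, the sheaf $E_m=f_*M^m$ satisfies $\ch(E_m)=\rk E_m$ in $H^*(A,\Q)$.
\end{lem}
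\begin{proof}
The derivations of degree $-1$ of $H^*(X,\Q)$ which kill all Chern classes of $X$ form a Hodge structure $\mathfrak D$. Restriction to $H^1$ is a morphism $\mathfrak D\to H_1(X,\Q)$. Its image contains $O$, hence $V$. For $v\in V$, choose $\partial_v\in\mathfrak D$ over $v$. By \eqref{lef}, its restriction to $H^2$ is independent of the choice.

Let $l$ be an integral ample class. Then $\phi(v)=\partial_vl$ is an injective morphism of Hodge structures $V\to H^1(X,\Q)(1)$, and \eqref{lef} gives
$$
\phi(v)(v')\int_Xl^n=n\int_X\phi(v)\,\phi(v')\,l^{n-1}.
$$
By the Hodge-Riemann relations, $\theta(v,v'):=\phi(v)(v')$ is a nondegenerate alternating form of type $(1,1)$ on $V$. Let $A$ be a quotient of the Albanese variety with $H^1(A,\Q)=\phi(V)$, and let $f\colon X\to A$ be the induced morphism. The nondegeneracy of $\theta$ gives (1), and we identify $V$ with $H_1(A,\Q)$. Then $\theta\in\NS(A)_\Q$. We have
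\begin{equation}\label{contract}
\partial_vf^*=f^*\iota_v\qquad\mbox{on }H^*(A,\Q),
\end{equation}
because this holds on $H^1(A,\Q)$. So every $\partial_v$ kills $l-f^*\theta$. Let $M$ be a line bundle whose class is a positive multiple of $l-f^*\theta$, so large that $R^if_*M^m=0$ for all $i,m\ge1$. Then (2) holds.

The class $x=e^{mc_1(M)}\td(X)$ is killed by every $\partial_v$. The image of $\partial_v$ has no component in top degree, so for $y\in H^*(A,\Q)$ we have
$$
\int_Af_*x\cdot\iota_vy=\int_X\partial_v(x\cdot f^*y)=0 .
$$
The classes $\iota_vy$ span $H^{<2g}(A,\Q)$. Hence $f_*x\in H^0(A,\Q)$, and Grothendieck-Riemann-Roch gives (3). For large $m$ the sheaf $E_m$ is nonzero, so $\ch(E_m)\ne0$. It therefore has positive rank, and $f$ is surjective.
\end{proof}

We identify real $(1,1)$-classes on $A$ with constant forms. For such a form $\theta$ and an $\omega$-loop $\gamma$, it follows from \eqref{contract} and Lemma \ref{fibration} (2) that
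\begin{equation}\label{height}
h_\gamma(f^*\theta)=\theta(v_\gamma,iv_\gamma),\qquad h_\gamma(M)=0 .
\end{equation}

\begin{lem}\label{stable}
There is an ample class $H\in\NS(A)_\R$ such that all the torsion-free sheaves $E_m$ are slope semistable with respect to $H$.
\end{lem}
\begin{proof}
\emph{Step 1. The class $H$.} Choose $\omega$-loops whose orbit classes $v_1,\dots,v_r$ form a basis of $O$. For $\theta\in\NS(A)_\R$ put $h(\theta)=\sum_j\theta(v_j,iv_j)$. We claim that $h(\theta)>0$ if $\theta$ is nef and nonzero. Otherwise $\iota_{v_j}\theta=0$ for all $j$, as $\theta$ is semipositive. Write $\theta=\sum t_a\theta_a$, with $\theta_a\in\NS(A)_\Q$ and the $t_a$ linearly independent over $\Q$. The $v_j$ are rational, so they lie in the kernel of each $\theta_a$. This kernel is a Hodge substructure of $V$, so $\theta_a=0$ by the minimality of $V$. This proves the claim.

Thus the set of nef classes with $h(\theta)=1$ is compact. The function $\theta^g$ vanishes on nef classes which are not ample, so its maximum on this set is attained at an ample class $H$. By Lagrange multipliers, $\theta\mapsto\theta\cdot H^{g-1}$ is a positive multiple of $h$.

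\emph{Step 2. A class of positive degree.} Suppose that $E_m$ is not $H$-semistable. Choose a subsheaf $S\subset E_m$ of positive degree and of minimal rank. Every nonzero torsion-free quotient of $S$ has degree at least $\deg S$. For $\zeta\in N_1(A)_\R$, let $\mu(\zeta)$ be the infimum of the $\zeta$-slopes of these quotients. Then $\mu(H^{g-1})>0$.

Fix an ample line bundle $N$ on $A$ such that $S\otimes N$ is globally generated and $M\otimes f^*N$ is ample. The function $\mu$ is concave, and $\mu(\zeta)\ge-N\cdot\zeta$ on the dual of the nef cone. Hence it is continuous near $H^{g-1}$.

We now write line bundles additively. Let $\pi\colon Y\to X$ be a projective log resolution of the base ideal of $f^*S\to M^m$, and put $p=f\pi$. Then $m\pi^*M=M_1+\Delta$, where $\Delta$ is effective and $M_1$ is a quotient of $p^*S$. Let $d=n-g$, and let $F$ be a general fibre of $p$. For an integer $k>0$ put
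$$
P=kM_1+\pi^*M,\qquad\Theta=p_*(P^{d+1})\in\NS(A)_\Q .
$$
The restriction of $P$ to $F$ is nef and big, so $P^d\cdot F>0$.

Let $H'$ be a rational ample class on $A$. Let $C$ be a general complete intersection curve for a large multiple of $H'$, with $C=A$ if $g=1$. By the Mehta-Ramanathan theorem \cite{mr}, the Harder-Narasimhan filtration of $S$ restricts to that of $S|_C$. So the minimal slope of $S|_C$ is $\mu([C])$, and $M_1-\mu([C])F$ is nef on $p^{-1}(C)$. The class $\pi^*M+(N\cdot C)F$ is nef there too. Hence so is $P-(k\mu([C])-N\cdot C)F$. Its top self-intersection is nonnegative, which means
$$
\Theta\cdot C\ge(d+1)\big(k\mu([C])-N\cdot C\big)\,P^d\cdot F .
$$
This inequality is homogeneous in $[C]$. Letting $H'\to H$, we may replace $[C]$ by $H^{g-1}$. Fix $k$ so large that the right-hand side is then positive. We get $h(\Theta)>0$. So $\Theta(v,iv)>0$ for the orbit class $v$ of some $\omega$-loop $\gamma$.

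\emph{Step 3. The contradiction.} Choose linear coordinates $z_1,\dots,z_g$ on the universal cover of $A$ such that $v=(1,0,\dots,0)$. Put
$$
\eta=\tfrac i2\,dz_1\wedge d\bar z_1,\qquad\eta'=\tfrac i2\textstyle\sum_{j\ge2}dz_j\wedge d\bar z_j .
$$
The class $P+(k+1)p^*N$ is nef. So for a suitable $\lambda>0$, the class $\xi_s=P+p^*(\lambda\eta+s\eta')$ is nef for all $s\ge\lambda$. Both $\xi_s^n$ and $n\,\xi_s^{n-1}\cdot p^*\eta$ are polynomials of degree $g-1$ in $s$. We compare their leading coefficients, using $\eta^2=0$ and $\Theta\wedge\eta'^{\,g-1}=\Theta(v,iv)\,\eta\wedge\eta'^{\,g-1}$, and find
$$
\lim_{s\to\infty}\frac{\xi_s^n}{n\,\xi_s^{n-1}\cdot p^*\eta}=\lambda+\frac{\Theta(v,iv)}{(d+1)\,P^d\cdot F}>\lambda .
$$
By Proposition \ref{morse}, $\xi_s-t\,p^*\eta$ is big for some $t>\lambda$ and some large $s$. Add $k\Delta$ and push forward to $X$. It follows that
$$
(km+1)M+(\lambda-t)f^*\eta+s\,f^*\eta'
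$$
is pseudo-effective. By \eqref{height}, the value of $h_\gamma$ on this class is $\lambda-t<0$. This contradicts Theorem \ref{positive}.
\end{proof}

\begin{prop}\label{vector}
We have $h^0(X,T_X)\ge g$.
\end{prop}
\begin{proof}
We may assume $g>0$. We first check that $E_m$ is semistable for every polarization. This is clear if $g=1$. If $g\ge2$, let $G_j$ be the torsion-free stable quotients of a Jordan-H\"older filtration of $E_m$ with respect to $H$. They have degree zero. The Bogomolov inequality for K\"ahler classes \cite[Corollary 3]{bs} and the Hodge index theorem give
$$
\ch_2(G_j)H^{g-2}\le\ch_2(G_j^{**})H^{g-2}\le\frac{c_1(G_j)^2H^{g-2}}{2\rk G_j}\le0 .
$$
The left-hand terms add up to zero, so equality holds throughout. Hence $c_1(G_j)=0$, and by the equality case in \cite{bs}, $G_j^{**}$ is a Hermitian flat bundle. This proves the assertion.

We now use two results of Simpson. First, a slope semistable torsion-free sheaf on a polarized manifold whose Chern character is its rank is a successive extension of Hermitian flat bundles \cite[Theorem 2]{si}. Second, such extensions carry flat holomorphic connections which are compatible with tensor products, and for which all bundle maps are parallel; see \cite[Corollary 3.10 and the remarks after it]{si} and \cite{de}.

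Thus the $E_m$ carry connections $\nabla$ for which the multiplication maps $E_m\otimes E_{m'}\to E_{m+m'}$ are parallel. For an invariant vector field $\zeta$ on $A$, the operator $\nabla_\zeta$ is a degree zero derivation of the graded algebra $\oo_A\oplus\bigoplus_{m\ge1}E_m$. The relative Proj of this algebra is $X$. So $\zeta$ lifts to a vector field on $X$.
\end{proof}

Since $X$ is not uniruled, $\Aut^0(X)$ contains no copy of $\mathbb G_a$ or $\mathbb G_m$. By Chevalley's theorem it is an abelian variety $B$, of dimension $h^0(X,T_X)$. By the theorem of Nishi and Matsumura, there are a finite subgroup $G\subset B$ and an equivariant morphism $X\to B/G$, with fibre $X_0$, such that $X\cong B\times^GX_0$. See \cite{br}, and \cite[Theorem 3.1]{xu} for this formulation.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety which is not uniruled, let $\omega$ be a K\"ahler form on $X$, and let $B=\Aut^0(X)$. Then

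(1) There is a diffeomorphism $\Phi$ isotopic to the identity such that $\Phi^{-1}B\Phi$ preserves $\omega$. The resulting map $\Flux\colon\pi_1(B)\to\Gamma_\omega$ is injective with finite cokernel.

(2) $X$ has a finite \'etale cover $B\times X_0$ with $2\dim B=\rk\Gamma_\omega$. In particular, $\kappa(X)\le n-\frac12\rk\Gamma_\omega$.

(3) A compact connected Lie group acting effectively and symplectically on $(X,\omega)$ is a torus of dimension at most $2\dim B$.
\end{thm}
\begin{proof}
(1) The average $\bar\omega$ of $\omega$ over $B$ is a K\"ahler form in the same class. Moser's method gives $\Phi$ with $\Phi^*\bar\omega=\omega$, and $\Phi^{-1}B\Phi$ preserves $\omega$. So an orbit map sends $H_1(B,\Q)$ into $O$. It does so injectively, since its composition with $X\to B/G$ is an isogeny up to translation. By Proposition \ref{vector},
$$
2\dim B\le\dim O\le\dim V=2g\le2\dim B .
$$
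Hence $\pi_1(B)$ has finite index in the group of orbit classes of $\omega$-loops. This group is identified with $\Gamma_\omega$ by \eqref{lef}.

(2) This follows from (1) and $X\cong B\times^GX_0$.

(3) McDuff \cite{m3} proved that a closed symplectic manifold with a nontrivial Hamiltonian circle action has a nonzero genus zero Gromov-Witten invariant, in a nonzero class, with a point constraint. On $X$, this would give a rational curve through every point. So every circle subgroup of the given group has nonzero flux. Brackets of symplectic vector fields are Hamiltonian, so the semisimple part of the group is trivial. The group is therefore a torus, and its fundamental group injects into $\Gamma_\omega$.
\end{proof}

Every element of $\pi_1(B)$ is represented by a homomorphism $\R/\Z\to B$, so Theorem \ref{result} follows.

\section{Some examples}
Theorem \ref{main} can be read in both directions. It computes flux groups from automorphisms, and it recovers holomorphic splittings from symplectic data.

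\begin{exam}
\emph{Blow-ups.} Let $Y$ be a non-uniruled projective manifold, and let $X$ be its blow-up along a smooth subvariety $Z$ of codimension at least two. By Blanchard's lemma \cite{bl}, $\Aut^0(X)$ is the identity component of the stabilizer of $Z$ in $\Aut^0(Y)$. So the rank of $\Gamma_\omega$ is twice the dimension of this stabilizer, whatever the size of the blow-up.

For instance, let $Y=E\times S$ be the product of an elliptic curve and a projective K3 surface, and let $Z$ be the graph of a morphism $E\to S$. Then $X\to E$ is always smooth. The flux group has rank two if the morphism is constant, and is zero otherwise.
\end{exam}

\begin{exam}
\emph{Symplectic products.} Suppose that a non-uniruled projective manifold $(X,\omega)$ is symplectomorphic to $T^{2k}\times N$, where the torus has a constant symplectic form and $N$ is any closed symplectic manifold. Then $\rk\Gamma_\omega\ge2k$. So a finite \'etale cover of $X$ splits off, holomorphically, an abelian variety of dimension at least $k$. More generally, two symplectomorphic non-uniruled projective manifolds have automorphism groups of the same dimension.
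\end{exam}

The assumption that $X$ is not uniruled cannot be omitted.

\begin{exam}\label{ruled}
Let $L$ be a line bundle of degree one on an elliptic curve $E$, and let $X=\PP(L\oplus L^{-1})$. Let $C_0$ be the section with $C_0^2=-2$, and let $F$ be a fibre. With any K\"ahler form, $X$ is symplectomorphic to a product $T^2\times S^2$ \cite{lm}. Hence $\Gamma_\omega$ has rank two.

However, $\Aut^0(X)$ preserves $C_0$ and its normal bundle, which has nonzero degree. So it acts trivially on $E$, and no holomorphic circle action has nonzero flux. Theorem \ref{positive} fails as well. Indeed $K_X\equiv-2C_0-2F$, so $h_\gamma(C_0)=-h_\gamma(F)<0$ for every $\omega$-loop of nonzero flux. In the proof of Proposition \ref{threshold}, the discs can now split off a fibre through $x$ and converge into $C_0$.
\end{exam}

In this example the flux still comes from circle actions, though not from holomorphic ones. We do not know whether that is so for all uniruled varieties. Nor do we know whether Theorem \ref{main} (1) holds for non-uniruled K\"ahler manifolds which are not projective. Theorem \ref{positive} applies to them, so only the arguments of Section 4 would have to be replaced.

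\end{document}
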